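\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\ind}{\mathrm{ind}}
\numberwithin{equation}{section}

\title{Symplectic Torelli groups and exotic diffeomorphisms of complete intersections of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
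We show that Donaldson's question on symplectic Torelli groups has a negative answer for every complete intersection surface of general type, beginning with the quintic. The quotient of the Torelli group by the squared Dehn--Seidel twists is always infinite: it contains a free abelian group of rank $\max\{1,\lfloor d/4\rfloor^3\}$, where $d$ is the largest degree of a defining equation. The generators are explicit twists along links of the singularity $x^3+y^3+z^4$. They are exotic diffeomorphisms when the canonical class is divisible by $8$ and the signature by $32$. The main tool is a lower bound for fixed point Floer homology that survives deformations of the symplectic class.
\end{abstract}

\section{Introduction}

Donaldson asked whether, for a closed simply connected symplectic $4$-manifold $(X,\omega)$, the group
\[
I(X,\omega):=\ker\big(\pi_0\Symp(X,\omega)\to\mathrm{Aut}\,H^*(X;\Z)\big)
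\]
coincides with the normal subgroup $D(X,\omega)$ generated by squared Dehn--Seidel twists along Lagrangian spheres. These squares are smoothly trivial \cite{Sei08}, so $D\subset K\subset I$, where
\[
K(X,\omega):=\ker\big(\pi_0\Symp(X,\omega)\to\pi_0\Diff(X)\big).
\]
The answer is yes for positive rational surfaces \cite{LLW}. Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz \cite{KLMM25} found elliptic surfaces on which some element of $I$ is \emph{exotic}, that is, isotopic to the identity through homeomorphisms but not through diffeomorphisms. For these surfaces the answer is no. You and Zhang \cite{YZ} did the same for complete intersections of general type in $\CP^4$ of bidegree $(5+32a,96b)$.

Our main result covers all multidegrees and gives elements of infinite order in $I/D$. For commuting classes $\phi_1,\dots,\phi_\ell$ and $k\in\Z^\ell$, write $\phi^k=\phi_1^{k_1}\cdots\phi_\ell^{k_\ell}$.

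\begin{thm}\label{thm:main}
Let $X$ be a smooth complete intersection surface of general type in a projective space, with the Fubini--Study form $\FS$. Let $d$ be the largest entry of its multidegree and put $\ell=\max\{1,\lfloor d/4\rfloor^3\}$. There are commuting classes $\phi_1,\dots,\phi_\ell\in I(X,\FS)$ with the following properties.
\begin{enumerate}
\item For every $k\ne0$, the class $\phi^k$ is not a product of squared Dehn--Seidel twists and their inverses. Hence $I(X,\FS)/D(X,\FS)$ contains $\Z^\ell$.
\item Suppose that the canonical class $K_X$ is divisible by $8$ and the signature $\sigma(X)$ by $32$. If $\sum k_i$ is odd, then $\phi^k$ is exotic, and so lies in $I(X,\FS)-K(X,\FS)$.
\end{enumerate}
\end{thm}

For hypersurfaces in $\CP^3$, the rank $\ell$ is asymptotic to $b_2(X)/64$. Among complete intersections, only the K3 surfaces are covered by neither part (1) nor \cite{LLW}. In $\CP^4$, part (2) applies to the bidegrees congruent to $(5,0)$ or $(7,6)$ modulo $8$, which include those of \cite{YZ}.

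The arguments of \cite{KLMM25,YZ} rest on a $\Z/2$-valued smooth obstruction. They give no information about even powers, and they need congruences that no hypersurface in $\CP^3$ satisfies. Elements of infinite order in $I/D$ were found for Milnor fibers, which have boundary, in \cite{KLMM24}. A smoothly trivial counterexample on a blow-up of a K3 surface has been announced by Du and Li; see \cite[\S1.1]{KLMM25}.

Part (1) is the main contribution of this paper. Part (2) applies existing gauge theory to the same maps. Baraglia and Konno \cite{BK24} first produced exotic diffeomorphisms of complete intersections, assuming that $32$ divides both $K_X$ and $\sigma(X)$. Konno \cite{Kon} recently weakened the condition on the Chern class to divisibility by $8$, and applied this to Seifert twists in elliptic surfaces.\\

Part (1) uses no gauge theory. It follows from a general statement about the boundary twists of certain domains, which we call \emph{balanced} (Definition \ref{def:bal}).

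\begin{thm}\label{thm:general}
Let $(X,\omega)$ be a closed simply connected symplectic $4$-manifold with $[\omega]=K_X$. Let $M_1,\dots,M_\ell$ be disjoint balanced domains in $X$, with boundary twists $\phi_1,\dots,\phi_\ell$. Then $k\mapsto\phi^k$ is an injective homomorphism $\Z^\ell\to I(X,\omega)/D(X,\omega)$.
\end{thm}

A product of squared Dehn--Seidel twists becomes trivial under a generic small deformation of $[\omega]$, by Seidel's fragility theorem \cite{Sei08}. We show that the Floer homology of $\phi^k$ stays large under such a deformation. The fixed point set of $\phi^k$ contains $|k_i|$ copies of $\partial M_i$. The balancing condition makes the augmented action, in the sense of Ginzburg and G\"urel \cite{GG}, almost equal on all of them. In dimension four this leaves almost no room to cancel the classes coming from $H_1(\partial M_i;\F_2)$. For Floer theory of such twists on Liouville domains, see \cite{CDK,Ulj}.

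\begin{rmk}
We do not know whether $\phi^k$ is exotic outside the range of part (2). By part (1), for every $X$ in Theorem \ref{thm:main}, either all $\phi^k$ with $k\neq0$ are exotic or $K(X,\FS)/D(X,\FS)$ is infinite.
\end{rmk}

The paper proceeds as follows. Section \ref{sec:pre} defines balanced domains and recalls fragility and Floer homology. Section \ref{sec:cx} describes the Floer complex of $\phi^k$. Section \ref{sec:rank} bounds its homology from below and proves Theorem \ref{thm:general}. Section \ref{sec:emb} places balanced domains in complete intersections. Section \ref{sec:smooth} treats smooth isotopy, and Section \ref{sec:end} completes the proof of Theorem \ref{thm:main}.

\section{Preliminary}\label{sec:pre}

Throughout, $(X,\omega)$ is a closed simply connected symplectic $4$-manifold and $K_X=-c_1(X,\omega)$. Since $H^1(X;\R)=0$, the identity component of $\Symp(X,\omega)$ is $\Ham(X,\omega)$.

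\begin{defn}[Balanced domains]\label{def:bal}
Let $M\subset X$ be a compact codimension-zero submanifold with connected boundary $Y$, and let $N$ be a positive integer. We call $M$ balanced of weight $N$ if $Y$ has a collar $U=[N-\rho,N+\rho]\times Y$ with $M\cap U=\{r\le N\}$ and $\omega|_U=\dd(r\lambda)$, where $r$ is the first coordinate and $\lambda$ is a contact form such that:
\begin{itemize}
\item[(B1)] the Reeb flow $R_t$ is an effective action of $\R/\Z$;
\item[(B2)] $\xi=\ker\lambda$ has an invariant complex structure compatible with $\dd\lambda$, and a nowhere vanishing section $\zeta$ with $\dd R_t(\zeta)=e^{-2\pi iNt}\,\zeta\circ R_t$;
\item[(B3)] $H_1(Y;\Z)$ is finite of even order.
\end{itemize}
\end{defn}

The point of the definition is that the radius of $\partial M$ equals the rotation speed in (B2).

Let $h(r)$ be a function with $h'=-k$ near $r=N-\rho$ and $h=0$ near $r=N+\rho$, where $k\in\Z$. The map
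\begin{equation}\label{equ:twist}
(r,y)\longmapsto(r,R_{h'(r)}y)
\end{equation}
is the time-one Hamiltonian flow of $h$, and it extends by the identity to $X$. For $k=1$, its class $\phi\in\pi_0\Symp(X,\omega)$ is the \textbf{boundary twist} of $M$. Linear interpolation between profiles shows that (\ref{equ:twist}) represents $\phi^k$ in general. By (B3), every class in $H^2(X;\R)$ has a representative that vanishes near $U$. As $H^*(X;\Z)$ is torsion free, $\phi\in I(X,\omega)$.\\

\textbf{We next recall what happens to squared twists when the symplectic form is deformed.}

\begin{lem}\label{lem:fragile}
Let $\Phi\in\Symp(X,\omega)$ be symplectically isotopic to a product of maps $\tau_{L_j}^{\pm2}$, for Lagrangian spheres $L_j$. Let $\beta$ be a closed $2$-form with $\Phi^*\beta=\beta$ and $\int_{L_j}\beta\ne0$ for all $j$. Then $\Phi\in\Ham(X,\omega+\kappa\beta)$ for all small $\kappa>0$.
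\end{lem}

\begin{proof}
Put $\omega_\kappa=\omega+\kappa\beta$. Let $\mathcal F$ be the set of $\Psi\in\Symp(X,\omega)$ that are $C^\infty$-limits, as $\kappa\to0^+$, of a family $\Psi_\kappa\in\Ham(X,\omega_\kappa)$. This is a group. It contains $\Ham(X,\omega)$, because one can use the same Hamiltonian function for every $\kappa$.

Choose $\beta'$ cohomologous to $\beta$ which, in a Weinstein neighborhood of $L_j$, is a nonzero multiple of the pullback of the round area form. By \cite[Proposition 1.1]{Sei08} and its proof, $\tau_{L_j}^2$ is a limit of maps in $\Ham(X,\omega+\kappa\beta')$ supported in this neighborhood. Moser's argument identifies $\omega+\kappa\beta'$ with $\omega_\kappa$ by diffeomorphisms that tend to the identity. Thus $\tau_{L_j}^2\in\mathcal F$, and so $\Phi\in\mathcal F$.

The maps $\Phi_\kappa^{-1}\Phi$ preserve $\omega_\kappa$ and tend to the identity. In Weinstein neighborhoods of the diagonal, chosen smoothly in $\kappa$, their graphs are graphs of small closed, hence exact, $1$-forms. So they are Hamiltonian for small $\kappa$.
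\end{proof}

\textbf{The other ingredient is Floer homology.} Let $Z\to S^1=\R/\Z$ be a bundle with fiber $X$, and let $\Theta$ be a closed $2$-form on $Z$ that is symplectic on the fibers. Its kernel is a connection $\nabla$. Assume that the monodromy $\Psi\in\Symp(X,\omega)$ has nondegenerate fixed points. They correspond to the flat sections.

Given a fiberwise compatible almost complex structure $J$, a \emph{trajectory} from $x$ to $y$ is a family of sections $u(s,\cdot)$ that solves
\[
\partial_su+J\nabla_tu=0
\]
and converges to the flat sections $x$ and $y$ as $s\to+\infty$ and $s\to-\infty$, respectively. Its energy is $E(u)=\int|\partial_su|^2=\int u^*\Theta$. Let $\Lambda$ be the Novikov field over $\F_2$, with variable $q$. For generic $J$, the count of index one trajectories with weights $q^{E(u)}$ is a differential on the $\Lambda$-vector space spanned by the flat sections. Its homology $HF(\Psi,\omega)$ depends only on the symplectic isotopy class of $\Psi$, and
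\begin{equation}\label{equ:pss}
\dim_\Lambda HF(\Psi,\omega)=b_2(X)+2\quad\text{if }\Psi\in\Ham(X,\omega).
\end{equation}
In dimension four the required semipositivity conditions always hold; see \cite{HS,PSS,Sei97,Sei08}. Since we argue by contradiction, only the Hamiltonian case is needed for Theorem \ref{thm:general}.

In a trivialization we write $\Theta=\omega-\dd H\wedge\dd t$, with $\iota_{X_H}\omega=-\dd H$. The Conley--Zehnder index $\mu$ is normalized so that the path $e^{2\pi iat}$, $0\le t\le1$, has index $2\lfloor a\rfloor+1$ for $a\notin\Z$.

We also use the standard computation of local Floer homology.

\begin{thm}[{\cite{Poz}; see also \cite{CFHW,BPS}}]\label{thm:poz}
Let $P$ be a closed connected Morse--Bott manifold of $1$-periodic orbits of a Hamiltonian on an exact symplectic manifold. Fix an isolating neighborhood of $P$ and a Morse function on $P$, and perturb the Hamiltonian by $\eta$ times an extension of this function. For small $\eta>0$, the orbits in the neighborhood are nondegenerate and correspond to the critical points. The trajectories that stay in the neighborhood define a differential $\partial_{\mathrm{loc}}$ over $\F_2$. Its homology is $H^*(P;\F_2)$, where critical points of Morse index $j$ have degree $j$.
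\end{thm}

\section{The Floer complex of a product of twists}\label{sec:cx}

In this section and the next we assume the hypotheses of Theorem \ref{thm:general}. Shrink the collars $U_i$ so that the sets $M_i\cup U_i$ are disjoint, and put $U=\bigcup U_i$. When working in one collar, we omit the index $i$ from $Y,\lambda,N$.

Fix a Morse function $G$ on $X$ that equals $c(r-N)$ on each collar. After rescaling $G$, we may assume that $c>0$ is smaller than every Reeb period, and that the only $1$-periodic orbits of $G$ are its critical points, all nondegenerate. Let $B$ be their number. \textbf{The number $B$ does not depend on $k$.}

Now fix $k\in\Z^\ell$. For $0<\varepsilon<\rho/4$, choose the profile $h$ on $U_i$ so that
\[
h'=-k_i\ \text{ for }r\le N-\varepsilon,\qquad h=0\ \text{ for }r\ge N+\varepsilon,\qquad k_ih''>0\ \text{ for }|r-N|<\varepsilon.
\]
If $k_i=0$, take $h=0$. Let $\Phi$ be the resulting representative of $\phi^k$, and let $Z$ be its mapping torus. Let $W$ be the union of $U$ and $X-\bigcup M_i$. On $W$ the map $\Phi$ is the time-one flow of $h$, extended by zero. So $Z|_W=W\times S^1$, and there the form induced by $\omega$ is $\omega-\dd h\wedge\dd t$. The function $G$ is $\Phi$-invariant, so we may add $-\dd G\wedge\dd t$ to this form on all of $Z$.

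The flat sections outside $U$ are the $B$ critical points of $G$. Inside $U$ they correspond to the points $(r,y)$ with $R_Ty=y$, where $T=h'(r)+c$ is called the \emph{slope}. By the choice of $c$, they all satisfy $|r-N|<\varepsilon$. They form Morse--Bott manifolds of two kinds.
\begin{itemize}
\item If $T\in\Z$, we get a copy of $Y$. There are exactly $|k_i|$ such copies in $U_i$.
\item If $T\notin\Z$, we get finitely many circles. Here $NT\notin\Z$: otherwise $R_T$, an isometry of an invariant metric, would have a fixed point with trivial derivative, contrary to (B1).
\end{itemize}
The slopes that occur form a finite set independent of $\varepsilon$.

Perturb near these manifolds as in Theorem \ref{thm:poz}, by $\eta g$ with $|g|\le1$. For each copy of $Y$, take as isolating neighborhood a thin slab $\{a_-\le r\le a_+\}$, with $g=0$ near its boundary. Call the resulting $2$-form $\Theta$. On $U\times S^1$ we have
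\[
\Theta=\dd(r\lambda-H\,\dd t),\qquad H=h+G+\eta g.
\]
The flat sections in $U$ are called \textbf{collar generators}. Such a generator $x$ has a slope $T_x$ and an action $\mathcal A(x)=\int_x(r\lambda-H\,\dd t)$. It also has an index $\mu(x)$, computed in the trivialization of $TU$ given by $\partial_r$ and $\zeta$. Define
\[
\delta(x)=\mu(x)+2NT_x.
\]
Below, the constants in $O(\cdot)$ may depend on $k$, but not on $\varepsilon$ or $\eta$.

\begin{lem}\label{lem:index}
The following hold when $\eta$ is sufficiently small, depending on $\varepsilon$.
\begin{enumerate}
\item Every collar generator satisfies $\mathcal A(x)=NT_x+O(\varepsilon+\eta)$.
\item A critical point of Morse index $j$ on a copy of $Y$ in $U_i$ has $\delta=2-j$ if $k_i>0$, and $\delta=1-j$ if $k_i<0$.
\item Every collar generator with odd $\mu(x)$ satisfies $|\delta(x)|\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
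Before the perturbation, the action is $rT-h(r)-G(r)$. Since $|r-N|<\varepsilon$ and $h,G=O(\varepsilon)$ there, (1) follows.

For (2), suppose first that $T=0$. Then $Y$ is a Morse--Bott critical manifold of $h+G$, and a generator has $\mu=2-(\text{Morse index of }H)$. This Morse index is $j$ if $h''>0$ and $j+1$ if $h''<0$. For any other integer $T$, composing with the loop $R_{-Tt}$ reduces to the case $T=0$. By (B2), the index for slope $T$ is the index for slope $0$ plus $-2NT$.

On a copy of $Y$, the numbers $\mu$ and $\delta$ have the same parity, so (3) follows from (2). On a circle, the linearized flow is the sum of a shear in the plane spanned by $\partial_r$ and the Reeb field, and the rotation $e^{-2\pi iNTt}$ of $\xi$. The rotation has index $\mu_0=2\lfloor-NT\rfloor+1$. After the perturbation, the first plane contributes $0$ to one of the two generators and $\pm1$ to the other (see \cite{CFHW}). So the odd generator has index $\mu_0$, and $|\mu_0+2NT|<1$.
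\end{proof}

The next lemma is where the hypothesis $[\omega]=K_X$ enters.

\begin{lem}\label{lem:energyindex}
Let $u$ be a cylinder of sections of $Z$ from a collar generator $x$ to a collar generator $y$. Then $\ind(u)\equiv\mu(x)-\mu(y)\pmod2$ and
\begin{equation}\label{equ:ei}
2\int u^*\Theta+\ind(u)=\delta(x)-\delta(y)+O(\varepsilon+\eta).
\end{equation}
\end{lem}

\begin{proof}
Over $U\times S^1$ we have a primitive of $\Theta$ and a trivialization of the vertical tangent bundle. They define relative classes $\hat\Theta,\hat c_1\in H^2(Z,U\times S^1;\R)$, the second of them integral, with
\[
\int u^*\Theta=\mathcal A(x)-\mathcal A(y)+\hat\Theta(u),\qquad \ind(u)=\mu(x)-\mu(y)+2\hat c_1(u).
\]
This gives the congruence. By Lemma \ref{lem:index}(1), equation (\ref{equ:ei}) follows once we show $(\hat\Theta+\hat c_1)(u)=0$.

Since $H^1(X;\R)=0$, the restriction $H^2(Z;\R)\to H^2(X;\R)$ is injective. Since $[\omega]+c_1(X)=0$, the class $\hat\Theta+\hat c_1$ therefore vanishes in $H^2(Z;\R)$. So it is the coboundary of a class in $H^1(U\times S^1;\R)$. By (B3), that class is $a_i[\dd t]$ on $U_i\times S^1$ for some constants $a_i$.

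Each $\partial M_i$ is connected, so the outer ends of any two collars $U_i,U_j$ can be joined by a path $\gamma$ that otherwise avoids all $M_l\cup U_l$. On the annulus $\gamma\times S^1$, the form $\Theta$ has the primitive $-G\,\dd t$, which agrees with $r\lambda-H\,\dd t$ along the boundary. The vertical tangent bundle and its boundary trivializations are pulled back from $\gamma$. So $\hat\Theta$ and $\hat c_1$ both vanish on this annulus, and $a_i=a_j$. Finally, $(\hat\Theta+\hat c_1)(u)$ is a difference of two of the $a_i$, so it is zero.
\end{proof}

\section{The rank estimate}\label{sec:rank}

This section is devoted to the following proposition, from which Theorem \ref{thm:general} follows quickly.

\begin{prop}\label{prop:rank}
Let $\beta$ be a closed $2$-form on $X$ that vanishes near $U$ and near the critical points of $G$. For every $k\in\Z^\ell$ there is an $\varepsilon>0$ such that the map $\Phi$ above satisfies
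\[
\dim_\Lambda HF(\Phi,\omega+\kappa\beta)\ \ge\ \sum_i|k_i|-2B
\]
for all small $\kappa>0$.
\end{prop}

The form $\beta$ is $\Phi$-invariant, so it defines a closed form on $Z$. Put $\Theta_\kappa=\Theta+\kappa\beta$. The connection of $\Theta_\kappa$ agrees with that of $\Theta$ near every flat section and is close to it elsewhere. So for small $\kappa$ the two connections have the same flat sections, and $(Z,\Theta_\kappa)$ computes $HF(\Phi,\omega+\kappa\beta)$.

Fix an $\omega$-compatible almost complex structure $J_0$ on $X$ that is invariant under $R_t$ on the collars. It defines a fiberwise structure on $Z$, constant in $t$ on $W\times S^1$. We use a generic $\Theta_\kappa$-compatible $J$ close to $J_0$. \textbf{The parameters are chosen in the order $k$, $\varepsilon$, $\eta$, and then $\kappa$ and $J$.}

The first lemma is a standard bound for the energy needed to cross a level without orbits.

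\begin{lem}\label{lem:cross}
Let $V=\{r=a\}$ be a level in the interior of a collar. Suppose that $H$ depends only on $r$ near $V$, and that $V$ contains no $1$-periodic orbit. Then there is $\hbar>0$, depending only on $\dd H$ and $J_0$ near $V$, such that for $J$ close to $J_0$ every trajectory that meets $V\times S^1$ has energy at least $\hbar$.
\end{lem}

\begin{proof}
Otherwise there are $J_n\to J_0$ and trajectories $u_n$ with $E(u_n)\to0$ and $u_n(0,t_n)\in V$. We use the equation only in a fixed neighborhood $V'$ of $V$. The graph of $u_n$ is pseudo-holomorphic. Over a disc of radius $\varrho$, the part of the graph in $V'$ has area $O(E(u_n)+\varrho^2)$. The length--area inequality and the monotonicity lemma then give a fixed $\varrho>0$ such that, for large $n$, the disc of radius $\varrho$ around $(0,t_n)$ is mapped into $V'$.

By elliptic estimates, a subsequence converges on a smaller disc to a solution with $\partial_su=0$. This is a piece of an orbit of $H$, so it stays in $V$. Repeat the argument with centers moving along the circle $s=0$. After finitely many steps we obtain a $1$-periodic orbit in $V$, a contradiction.
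\end{proof}

The second lemma compares the deformed energy with the undeformed area. Its proof adapts an estimate of L\^e and Ono \cite{LO}.

\begin{lem}\label{lem:compare}
Fix $\varepsilon$ and $\eta$. For small $\kappa$ and $J$ close to $J_0$, every trajectory of $(\Theta_\kappa,J)$ satisfies $E(u)\le2\int u^*\Theta$.
\end{lem}

\begin{proof}
No flat section of $\Theta$ meets the support of $\beta$. By the Arzel\`a--Ascoli theorem there is $c_0>0$ such that, for all small $\kappa$, every section $\gamma$ that meets this support has $\|\nabla_t\gamma\|_{L^2}\ge c_0$.

Put $e(s)=\|\partial_su(s,\cdot)\|_{L^2}=\|\nabla_tu(s,\cdot)\|_{L^2}$. The integral $\int_{S^1}\beta(\partial_su,\partial_tu)\,\dd t$ vanishes when $e(s)<c_0$. In all cases its absolute value is at most $C_1e(s)(e(s)+1)$, with $C_1$ independent of $\kappa$ and $u$. It is therefore bounded by $C_2e(s)^2$, where $C_2=C_1(1+1/c_0)$. Hence
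\[
E(u)=\int u^*\Theta+\kappa\int u^*\beta\le\int u^*\Theta+\kappa C_2E(u),
\]
and it suffices to take $\kappa C_2\le1/2$.
\end{proof}

Let $\mathcal V$ be the span of the generators that lie on copies of $Y$ and have $\delta=0$. By Lemma \ref{lem:index}(2), they are the critical points of Morse index $2$ when $k_i>0$, and of Morse index $1$ when $k_i<0$. Their index $\mu=-2NT$ is even.

\begin{lem}\label{lem:local}
Choose the parameters sufficiently small in the stated order. Let $u$ be an index one trajectory between two collar generators, one of which lies in $\mathcal V$. Then both generators lie on the same copy of $Y$, and $u$ stays in its isolating slab.
\end{lem}

\begin{proof}
Let $u$ go from $x$ to $y$. One end has $\delta=0$. The other has odd $\mu$, so it has $|\delta|\le1$ by Lemma \ref{lem:index}(3). Thus $\delta(x)-\delta(y)\le1$. Lemmas \ref{lem:compare} and \ref{lem:energyindex} give
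\[
0\le E(u)\le\delta(x)-\delta(y)-1+O(\varepsilon+\eta)\le O(\varepsilon+\eta).
\]
Near the levels $r=N\pm\rho/2$, the form $\dd H$ does not depend on $\varepsilon$ or $\eta$. By Lemma \ref{lem:cross}, $u$ misses these levels once $\varepsilon$ and $\eta$ are small. So $u$ stays in one collar, where $\beta=0$ and $\Theta$ is exact. By Lemma \ref{lem:index}(1),
\[
E(u)=\mathcal A(x)-\mathcal A(y)=N(T_x-T_y)+O(\varepsilon+\eta).
\]
Hence $T_x-T_y=O(\varepsilon+\eta)$. The slopes lie in a fixed finite set, so $T_x=T_y$ for small $\varepsilon$ and $\eta$.

This common slope is an integer, so $x$ and $y$ lie on the same copy of $Y$, and $E(u)\le2\eta$. With $\varepsilon$ now fixed, apply Lemma \ref{lem:cross} to the two boundary levels of the slab. The resulting constant is independent of $\eta$, so for small $\eta$ the trajectory stays in the slab.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rank}]
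Rescale each collar generator by a power of $q$ given by its action, so that trajectories inside a slab have weight $1$. Let $\pi$ be the coordinate projection of the Floer complex onto $\mathcal V$. Extend the local differentials $\partial_{\mathrm{loc}}$ of the copies of $Y$ by zero on all other generators.

By Lemma \ref{lem:local}, the map $(\partial-\partial_{\mathrm{loc}})|_{\mathcal V}$ takes values in the span of the $B$ critical points of $G$. Likewise, $\pi(\partial-\partial_{\mathrm{loc}})$ vanishes on all collar generators. Both maps therefore have rank at most $B$. Since $\mathrm{im}\,\partial\cap\mathcal V\subset\mathrm{im}(\pi\partial)$, we get
\begin{align*}
\dim HF&\ge\dim(\ker\partial\cap\mathcal V)-\dim(\mathrm{im}\,\partial\cap\mathcal V)\\
&\ge\dim\mathcal V-\mathrm{rank}(\partial_{\mathrm{loc}}|_{\mathcal V})-\mathrm{rank}(\pi\partial_{\mathrm{loc}})-2B.
\end{align*}
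The first three terms in the last line give the dimension of the local homology in the degree $\delta=0$. By Theorem \ref{thm:poz}, each copy of $Y$ contributes $\dim H^2(Y;\F_2)$ or $\dim H^1(Y;\F_2)$. These two numbers are equal, and they are positive by (B3). There are $\sum|k_i|$ copies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The twists have disjoint supports, so $k\mapsto\phi^k$ is a homomorphism. Suppose that $\phi^k\in D(X,\omega)$ for some $k\ne0$. Replacing $k$ by a multiple, we may assume
\[
\sum|k_i|>2B+b_2(X)+2.
\]
Write $\phi^k$ as a product of maps $\tau_{L_j}^{\pm2}$. Each $[L_j]$ has square $-2$, so it is nonzero in $H_2(X;\R)$. Hence some class in $H^2(X;\R)$ pairs nontrivially with all of them. By (B3), this class has a representative $\beta$ as in Proposition \ref{prop:rank}.

Let $\Phi$ be the map given by that proposition. By Lemma \ref{lem:fragile}, $\Phi$ is Hamiltonian for $\omega+\kappa\beta$ when $\kappa>0$ is small. The lower bound of the proposition now contradicts (\ref{equ:pss}).
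\end{proof}

\section{Complete intersections containing balanced domains}\label{sec:emb}

Let $X\subset\CP^{n+2}$ have multidegree $d=d_1\ge\dots\ge d_n\ge2$. It is simply connected, and $K_X=\mathcal O_X(m)$ with $m=\sum d_j-n-3$. It is of general type exactly when $m\ge1$, which we assume. Normalize $\FS$ so that a line has area $1$. Then $[m\FS]=K_X$.

The smooth complete intersections of a given multidegree form a connected family, and cohomologous K\"ahler forms are joined by a linear path. By Moser's theorem, we are free to choose both the surface and the K\"ahler form in the class $K_X$.\\

\textbf{We begin with a model cone.} Define polynomials $f_1,\dots,f_{p-2}$ on $\C^p$ according to the value of $d$:
\[
\begin{array}{lll}
d\ge4:& p=3,& x^3+y^3+z^4;\\
d=3:& p=4,& x^3+y^3+w^2,\quad w-z^2;\\
d=2:& p=6,& xu+yv+w^2,\quad u-x^2,\quad v-y^2,\quad w-z^2.
\end{array}
\]
The condition $m\ge1$ ensures that $p-2\le n$, and $\deg f_j\le d_j$ in each case. Put $C_t=\{f_1=t,\ f_2=\dots=f_{p-2}=0\}$. Projection to $(x,y,z)$ identifies $C_t$ with $\{x^3+y^3+z^4=t\}$.

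Give $x,y,z,u,v,w$ the weights $4,4,3,8,8,6$. The corresponding action of $\R/\Z$ preserves $C_0$; let $R$ be its generator. Write $z_j=x_j+iy_j$ for the coordinates on $\C^p$ and $w_j$ for their weights. Then $\FS=\dd\alpha$ on $\C^p$, where
\[
\alpha=\frac{\sum(x_j\,\dd y_j-y_j\,\dd x_j)}{2\pi(1+\sum|z_j|^2)},\qquad
\nu:=\alpha(R)=\frac{\sum w_j|z_j|^2}{1+\sum|z_j|^2}.
\]
All weights are at least $3$, so $\{\nu\le2\}$ is a compact subset of the interior of the ball $\mathbb B=\{\sum|z_j|^2\le3\}$.

\begin{lem}\label{lem:cone}
The set $C_0\cap\{0<\nu\le2\}$ with the form $\FS$ is equivariantly symplectomorphic to $\big((0,2]\times Y,\dd(\nu\lambda)\big)$. Here $Y$ is the link of $x^3+y^3+z^4$, and $\lambda$ satisfies (B1)--(B3) with $N=1$.
\end{lem}

\begin{proof}
The form $\alpha$ is invariant, so $\iota_R\FS=-\dd\nu$. Let $L$ be the Liouville field of $\alpha$ on $C_0-\{0\}$. Then $\dd\nu(L)=\FS(L,R)=\nu$. The flow of $L$ gives the asserted identification, where $\lambda$ is the restriction of $\alpha$ to $Y=C_0\cap\{\nu=1\}$ and has Reeb field $R$. The function $\nu$ increases along the weighted real dilations, so $Y$ is equivariantly isotopic to the link. The action is effective because $\gcd(4,3)=1$.

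The bundle $\xi$ is equivariantly isomorphic to $TY/\R R\cong TC_0/\C R$. This gives it an invariant complex structure compatible with $\dd\lambda$. The residue form
\[
\Omega=\frac{\dd x\wedge\dd y\wedge\dd z}{\dd(x^3+y^3+z^4)}
\]
is nowhere zero on $C_0-\{0\}$ and has weight $4+4+3-12=-1$. The section $\zeta$ defined by $\Omega(R,\zeta)=1$ therefore satisfies (B2) with $N=1$.

By \cite{Bri,Mil}, the eigenvalues of the monodromy are $e^{2\pi i(a/3+b/3+c/4)}$, with $a,b\in\{1,2\}$ and $c\in\{1,2,3\}$. The order of $H_1(Y;\Z)$ is the absolute value of the product of the numbers $1-e^{2\pi i(a/3+b/3+c/4)}$. The product over $c$ is $4$ when $a+b=3$ and $1$ otherwise. So $H_1(Y;\Z)$ has order $16$.
\end{proof}

\begin{prop}\label{prop:emb}
The manifold $(X,m\FS)$ contains $\ell=\max\{1,\lfloor d/4\rfloor^3\}$ disjoint balanced domains of weight $1$. Each is diffeomorphic to the Milnor fiber of $x^3+y^3+z^4$, in such a way that the Reeb flow is the weighted circle action on the link. The class $K_X$ restricts to zero on each of them.
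\end{prop}

\begin{proof}
Put $e=\max\{1,\lfloor d/4\rfloor\}$. Then $e^p=\ell$ and $e\deg f_j\le d_j$. Also $e\le m$: this is clear when $e=1$, and for $d\ge8$ it follows from $m\ge d-4$.

Regard $\C^p\subset\CP^p\subset\CP^{n+2}$. Choose homogeneous coordinates $v_0,\dots,v_{n+2}$ such that $\CP^p=\{v_{p+1}=\dots=v_{n+2}=0\}$ and none of $v_0,\dots,v_p$ vanishes on $\mathbb B$. This is possible by taking the first $p+1$ coordinate hyperplanes close to the hyperplane at infinity. Let
\[
\Pi[v_0:\dots:v_{n+2}]=[v_0^e:\dots:v_{n+2}^e].
\]
The restriction of $\Pi$ to $\CP^p$ is unbranched over $\mathbb B$, so $\Pi^{-1}(\mathbb B)$ consists of $e^p=\ell$ disjoint copies of $\mathbb B$. For $0<\theta<1$, the form
\[
\omega^\theta=(1-\theta)\,\frac me\,\Pi^*\FS+\theta\,m\FS
\]
is K\"ahler on $\CP^{n+2}$ and cohomologous to $m\FS$. On each copy of $\mathbb B$ it tends to $\frac me\FS$ as $\theta\to0$.

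Let $\tilde f_1,\dots,\tilde f_{p-2}$ be the homogenizations of $f_1-t,f_2,\dots,f_{p-2}$, written in the variables $v_0,\dots,v_p$. Consider the equations of degrees $d_1,\dots,d_n$
\begin{equation}\label{equ:ci}
v_0^{\,d_j-e\deg f_j}\,(\tilde f_j\circ\Pi)=0\quad(j\le p-2),\qquad v_0^{\,d_j-1}v_{j+2}=0\quad(j>p-2).
\end{equation}
Along $\Pi^{-1}(\mathbb B)$ they cut out $\ell$ copies of $C_t\cap\mathbb B$. They do so transversally, except at the vertices when $t=0$.

Take $\theta>0$ and $t\neq0$ small. Then take $X$ to be a smooth complete intersection defined by a much smaller perturbation of (\ref{equ:ci}), with the form $\omega^\theta$. It contains $\ell$ disjoint pieces, each $C^\infty$-close to the Milnor fiber $C_t\cap\{\nu\le2\}$. The section $v_0$ does not vanish on these pieces, so $K_X$ restricts to zero there.

Put $r=\frac me\nu$. Since $e\le m$, the shell $\frac12\le r\le\frac32$ lies in $\{\nu<2\}$. Over this shell each piece is $C^\infty$-close to $C_0$. By Lemma \ref{lem:cone}, its symplectic form is thus close to $\dd(r\lambda)$ on $[\frac12,\frac32]\times Y$. As $H^2(Y;\R)=0$, the difference has a small primitive. Moser's argument gives a symplectic embedding of $\big([\frac34,\frac54]\times Y,\dd(r\lambda)\big)$ that is close to the inclusion. The part of the piece bounded by the image of $\{1\}\times Y$ is the required domain.
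\end{proof}

\section{An obstruction to smooth isotopy}\label{sec:smooth}

Let $\phi_1,\dots,\phi_\ell$ be the boundary twists of the domains $M_i$ of Proposition \ref{prop:emb}. Here we prove the following.

\begin{prop}\label{prop:smooth}
Suppose that $8\mid K_X$ and $32\mid\sigma(X)$. If $\sum k_i$ is odd, then $\phi^k$ is not smoothly isotopic to the identity.
\end{prop}

The proof is a variant of the arguments in \cite{BK24,KLMM25,Kon}. In particular, an obstruction that uses a square root of the twist appears in \cite{Kon}. We give a direct version for our maps.

For a smooth family $\mathcal E$ of spin$^c$ $4$-manifolds, let $\mathcal D$ be the index bundle of the Dirac operators. Let $H^+(\mathcal E)$ be a maximal positive subbundle of the bundle of second cohomology groups.

\begin{thm}[{\cite[Corollary 1.3]{BK22}}]\label{thm:bk}
Let $(X,\mathfrak s)$ be a closed spin$^c$ $4$-manifold with $b_1=0$, $b^+\equiv3\pmod4$ and odd Seiberg--Witten invariant. Every smooth family $\mathcal E$ of spin$^c$ $4$-manifolds with fiber $(X,\mathfrak s)$ over a compact base satisfies $c_1(\mathcal D)\equiv w_2(H^+(\mathcal E))\pmod2$.
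\end{thm}

The fourth-difference identity in the next proof is taken from \cite[\S2]{Kon}.

\begin{lem}\label{lem:w2}
Suppose that $8\mid K_X$ and $32\mid\sigma(X)$. Let $\mathcal E\to\Sigma$ be a smooth oriented $X$-bundle over a closed connected oriented surface, whose monodromy preserves $K_X$. Then $w_2(H^+(\mathcal E))=0$.
\end{lem}

\begin{proof}
The identity $K_X^2-\sigma(X)=4(1+b^+)$ gives $b^+\equiv3\pmod4$. The spin$^c$ structure with first Chern class $K_X$ has Seiberg--Witten invariant $\pm1$ by \cite{Tau}.

With coefficients in $\Z$ or $\F_2$, the Serre spectral sequence gives an exact sequence
\[
0\to H^2(\Sigma)\to H^2(\mathcal E)\to H^2(X)^{\mathrm{inv}}\to0.
\]
So $K_X/8$ extends to a class $a\in H^2(\mathcal E;\Z)$. Let $f$ be the pullback of the generator of $H^2(\Sigma;\Z)$. Since $X$ is spin, the vertical tangent bundle has $w_2=bf$ with $b\in\{0,1\}$. For each $j\in\Z$ it thus has a spin$^c$ structure with first Chern class $2ja+bf$. Let $P(j)\in\Z$ be the degree of the corresponding index bundle. By the families index theorem,
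\[
P(j)=\frac1{48}\int_{\mathcal E}\big((2ja+bf)^3-(2ja+bf)\,p_1\big).
\]
This is a polynomial of degree at most $3$ in $j$. Hence
\[
P(4)-4P(3)+6P(2)-4P(1)+P(0)=0,
\]
and $P(4)\equiv P(0)=-b\,\sigma(X)/16\equiv0\pmod2$. Now apply Theorem \ref{thm:bk} with $j=4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
Let $\psi_i$ be the monodromy of the Milnor fiber $M_i$, extended by the identity. It is a product of Dehn twists along $(-2)$-spheres in $M_i$, and $\psi_i^{12}$ is smoothly isotopic to $\phi_i^{\pm1}$ \cite[Proposition 2.14]{KLMM24}. Replacing $\psi_i$ by its inverse if necessary, we may assume that the sign is $+$. Then $\chi=\prod\psi_i^{6k_i}$ is a square root of $\phi^k$ in $\pi_0\Diff(X)$.

We first compute the action of $\chi$ on cohomology. By \cite{Bri}, $b^+(M_i)$ is the number of triples $(a,b,c)$ as in Lemma \ref{lem:cone} for which $a/3+b/3+c/4$ lies outside $(1,2)$. So $b^+(M_i)=2$. On $H^2(M_i;\R)$, the map $\psi_i^6$ acts like the involution $(x,y,z)\mapsto(x,y,-z)$. The quotient is the Milnor fiber of the $D_4$ singularity $x^3+y^3+z^2$, which is negative definite. So the $(-1)$-eigenspace of $\psi_i^6$ has $b^+=2$.

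The spaces $H^2(M_i;\R)$ are mutually orthogonal summands of $H^2(X;\R)$, and $\psi_i$ acts trivially on the complement of the $i$-th one. Since $\sum k_i$ is odd, $\chi$ acts as an involution whose $(-1)$-eigenspace has $b^+\equiv2\pmod4$.

Let $O^+$ be the group of isometries of $H^2(X;\R)$ that preserve the orientation of maximal positive subspaces. It retracts onto $\mathrm{SO}(b^+)\times\mathrm O(b^-)$. Let $\widetilde O$ be the double cover given by $\mathrm{Spin}(b^+)$, with kernel $\{\pm1\}$. By the computation above, the lifts to $\widetilde O$ of the action of $\chi$ have square $-1$. A reflection in a negative vector is conjugate into $\mathrm O(b^-)$, so both of its lifts have square $1$.

Let $\Gamma\subset\pi_0\Diff(X)$ be generated by the Dehn twists in the factorizations of the $\psi_i$. These twists preserve $K_X$, because $K_X|_{M_i}=0$, and they have order two in $\pi_0\Diff(X)$ \cite{Sei08}. Let $\widetilde\Gamma$ be the pullback of $\widetilde O$ to $\Gamma$. It is generated by the lifts of the twists, which are involutions. So every square in $\widetilde\Gamma$ is a product of commutators.

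Suppose that $\phi^k$ is smoothly trivial. Then a lift $\tilde\chi\in\widetilde\Gamma$ satisfies $\tilde\chi^2=-1$. Hence $-1=\prod_{j=1}^g[\tilde A_j,\tilde B_j]$ for some $\tilde A_j,\tilde B_j\in\widetilde\Gamma$. Their images in $\Gamma$ satisfy $\prod[A_j,B_j]=1$, so they are the monodromies of a smooth $X$-bundle $\mathcal E$ over the closed oriented surface of genus $g$. The class $w_2(H^+(\mathcal E))$ is the obstruction to lifting the cohomological monodromy to $\widetilde O$. It is nonzero, because the lifted product of commutators is $-1$. This contradicts Lemma \ref{lem:w2}.
\end{proof}

\section{Symplectic Torelli groups of complete intersections}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Rescaling $\FS$ by $m$ changes neither the symplectomorphisms nor the Lagrangian spheres. Let $\phi_1,\dots,\phi_\ell$ be the boundary twists of the domains in Proposition \ref{prop:emb}. Part (1) is then Theorem \ref{thm:general}.

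Each $\phi^k$ acts trivially on cohomology, so it is topologically isotopic to the identity by \cite{Qui,GGHKP}. Together with Proposition \ref{prop:smooth}, this proves part (2).
\end{proof}

Table \ref{tab:ex} lists some cases, computed from $\sigma(X)=\frac13(n+3-\sum d_j^2)\prod d_j$. Its last row is the smallest bidegree treated in \cite{YZ}.

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|c|}
\hline
Multidegree & $m$ & $\sigma(X)$ & Subgroup of $I/D$ & $\phi_i$ exotic\\
\hline
$(5)$ & $1$ & $-35$ & $\Z$ & not known\\
$(2,2,2,2)$ & $1$ & $-48$ & $\Z$ & not known\\
$(12)$ & $8$ & $-560$ & $\Z^{27}$ & not known\\
$(7,6)$ & $8$ & $-1120$ & $\Z$ & yes\\
$(8,5)$ & $8$ & $-1120$ & $\Z^{8}$ & yes\\
$(96,37)$ & $128$ & $-12526720$ & $\Z^{13824}$ & yes\\
\hline
\end{tabular}
\caption{Instances of Theorem \ref{thm:main}. Here $K_X=\mathcal O_X(m)$.}
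\label{tab:ex}
\end{table}

\end{document}
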